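\documentclass[a4paper,british]{amsart}
\usepackage{babel,amssymb,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\setlist[enumerate]{label=(\thethm.\arabic*),leftmargin=*}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\wtilde}{\widetilde}
\newcommand{\what}{\widehat}
\newcommand{\Olog}{\Omega_{\log}}
\DeclareMathOperator{\Aut}{Aut}
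\DeclareMathOperator{\Mod}{Mod}

\title[Topological characterization of moduli spaces of curves]{Strong rigidity
and the topological characterization of moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that moduli spaces of curves are determined by their topology.  If a
normal quasi-projective variety is homotopy equivalent to a finite \'etale cover
of the moduli stack of $n$-pointed curves of genus $g$, and if both have
dimension $3g-3+n \geq 3$, then the two are isomorphic up to complex
conjugation.  No assumption is made at infinity.  For $g \geq 4$, it follows
that every normal quasi-projective variety homeomorphic to the singular space
$\cM_{g,n}$ is isomorphic to $\cM_{g,n}$.  The Satake compactification of
$\cM_g$, and the Deligne-Mumford compactification together with its boundary,
are characterized in the same way.
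\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Strong rigidity for compact varieties}

The topology of a complex variety rarely determines its complex structure.  The
best-known exceptions are the projective spaces and the compact locally
symmetric varieties.

\begin{thm}[Strong rigidity, \cite{Siu80,Siu81}]
  Let $X$ be a compact complex manifold of dimension at least two whose
  universal cover is an irreducible bounded symmetric domain.  Then, every
  compact K\"ahler manifold homotopy equivalent to $X$ is biholomorphic to $X$
  or to its conjugate.  \qed
\end{thm}

Greb, Kebekus and Peternell \cite{GKP} began to study such statements for the
singular varieties of minimal model theory.  They consider quasi-\'etale
quotients of compact locally symmetric varieties and of tori, as well as
projective spaces, and ask in each case whether a homeomorphic variety must be
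of the same kind.

In the locally symmetric case, the proofs have two parts.  First, harmonic maps
are used to deform the homotopy equivalence to a holomorphic or
conjugate-holomorphic map.  Second, this map is seen to be bijective, because it
preserves the fundamental class and cannot kill the class of a compact
subvariety.  The second part is short, but it depends entirely on compactness.

\subsection{Moduli spaces of curves}

This paper treats the moduli space $\cM_{g,n} = \Mod_{g,n} \backslash
\cT_{g,n}$, the quotient of Teichm\"uller space by the pure mapping class group.
It is a klt variety that is neither compact nor, in general, locally symmetric.
If $\Gamma \subset \Mod_{g,n}$ is torsion-free and of finite index, we write
\[
  X_\Gamma := \Gamma \backslash \cT_{g,n}.
\]
This is a smooth, aspherical, quasi-projective variety of dimension $3g-3+n$.

The question of strong rigidity for these spaces goes back to the work of Siu
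and of Jost-Yau \cite{JY87}.  Its analytic part is difficult because the
Weil-Petersson metric is incomplete, and was settled by Daskalopoulos and Mese.
In \cite{DMa}, they deduce rigidity among those smooth quasi-projective
varieties that have a compactification with boundary of codimension at least
three.  This is a severe condition: $\cM_g$ itself has no normal projective
compactification of this kind, see Remark~\ref{rem:small}.  In \cite{DMb}, they
construct pluriharmonic maps from arbitrary smooth quasi-projective varieties,
and give a criterion for these maps to be holomorphic.

Without a condition at infinity, the second part of the classical argument
breaks down.  The holomorphic map is not known to be proper, and there is no
fundamental class to preserve.  In fact, if $n=0$ then $X_\Gamma$ has real
dimension $6g-6$ but cohomological dimension only $4g-5$, \cite{Har86}.  It is
not even clear that a homotopy equivalence must have dense image.

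\subsection{Main results of this paper}

Section~\ref{sec:3} establishes strong rigidity of moduli spaces among all
normal quasi-projective varieties.  Varieties are complex and irreducible
throughout, and topological notions refer to the Euclidean topology.

\begin{thm}[Strong rigidity of moduli spaces, see Theorem~\ref{thm:rigid}]
  Assume that $3g-3+n \geq 3$.  Let $M$ be a normal quasi-projective variety
  that is homotopy equivalent to $X_\Gamma$.  Then, $\dim M \geq 3g-3+n$.  In
  case of equality, $M$ is isomorphic to $X_\Gamma$ or to its conjugate.
\end{thm}

Section~\ref{sec:4} applies this to the singular moduli space and to its two
classical compactifications.

\begin{thm}[Topological $\cM_{g,n}$, see Theorem~\ref{thm:coarse}]
  If $g \geq 4$, then every normal quasi-projective variety homeomorphic to
  $\cM_{g,n}$ is isomorphic to $\cM_{g,n}$.
\end{thm}

\begin{thm}[Satake compactification, see Theorem~\ref{thm:satake}]
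  If $g \geq 4$, then every normal projective variety homeomorphic to the
  normalized Satake compactification of $\cM_g$ is isomorphic to it.
\end{thm}

\begin{thm}[Deligne-Mumford compactification, see Theorem~\ref{thm:dm}]\label{thm:intro-dm}
  Let $M$ be a normal projective variety and let $B \subset M$ be Zariski
  closed.  If $g \geq 4$ and if the pair $(M,B)$ is homeomorphic to
  $(\Mbar_{g,n}, \partial \Mbar_{g,n})$, then the two pairs are isomorphic.
\end{thm}

We do not know if the boundary can be forgotten in Theorem~\ref{thm:intro-dm},
and we do not treat moduli spaces of dimension two.  The question of \cite{GKP}
on projective space is not addressed here.

The harmonic maps in our proofs are those of Daskalopoulos and Mese.  The new
ingredient is an algebraic analogue of Whitehead's theorem, which replaces the
second part of the classical argument.

\begin{thm}[Algebraic homotopy equivalences, see Theorem~\ref{thm:whitehead}]
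  Let $X$ be a smooth quasi-projective variety that carries a principally
  polarized Abelian scheme with quasi-finite moduli map.  Let $M$ be a normal
  quasi-projective variety of the same dimension.  Then, every morphism $M \to
  X$ that is a homotopy equivalence is an isomorphism.
\end{thm}

In the proof, modular forms take over the role of the fundamental class.  They
appear in the cohomology of the fibre powers of the Abelian scheme, a device
that goes back to Kuga-Shimura \cite{KS65}.  For related results on
\emph{proper} morphisms to Abelian varieties and compact ball quotients, see
Liu-Maxim-Wang \cite{LMW21}.  The passage from smooth to singular spaces in
Section~\ref{sec:coarse} follows the method of \cite[Sect.~2]{GKP}.

\section{Morphisms that are homotopy equivalences}
\label{sec:2}

A morphism between smooth varieties of equal dimension can be a homotopy
equivalence without being injective or surjective, as any self-map of $\bC^d$
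shows.  We prove that this cannot happen if the target carries enough modular
forms.  Write $\cA_h$ for the moduli space of principally polarized Abelian
varieties of dimension $h$, and $\cA_h^*$ for its Satake compactification.

\begin{defn}[Variety of Torelli type]
  A smooth quasi-projective variety $X$ is \emph{of Torelli type} if there is a
  connected finite \'etale cover $X' \to X$ and a principally polarized Abelian
  scheme $\sA \to X'$ whose moduli map $X' \to \cA_h$ is quasi-finite.
\end{defn}

\begin{thm}[Algebraic homotopy equivalences]\label{thm:whitehead}
  Let $\varphi : M \to X$ be a morphism from a normal quasi-projective variety
  to a variety of Torelli type.  If $\varphi$ is a homotopy equivalence, then
  $\varphi$ is dominant.  If additionally $\dim M = \dim X$, then $\varphi$ is
  an isomorphism.
\end{thm}

\subsection{Preparation for the proof of Theorem~\ref*{thm:whitehead}}

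\begin{notation}[Logarithmic volume forms]
  If $Y$ is a smooth quasi-projective variety of dimension $m$, let $\Olog(Y)$
  be the space of regular $m$-forms on $Y$ that have at most simple poles along
  the boundary of a simple normal crossing compactification.  By
  \cite[Sect.~3.2]{Del71}, taking cohomology classes identifies $\Olog(Y)$ with
  the piece $F^m H^m(Y,\, \bC)$ of the Hodge filtration.
\end{notation}

\begin{lem}\label{lem:hodge}
  Let $\psi : N \to Y$ be a morphism of quasi-projective varieties, where $Y$ is
  smooth of dimension $m$.  Assume that $\psi^* : H^m(Y,\, \bQ) \to H^m(N,\,
  \bQ)$ is bijective.
  \begin{enumerate}
    \item\label{il:h1} If $\Olog(Y) \neq 0$, then $\psi$ is dominant.

    \item\label{il:h2} If $\dim N = m$ and if $N' \to N$ is a projective
    resolution of singularities, then the pull-back map $\Olog(Y) \to \Olog(N')$
    is bijective.
  \end{enumerate}
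\end{lem}
\begin{proof}
  The functor $F^m$ is exact on mixed Hodge structures, and $F^m H^\bullet(W,\,
  \bC) = 0$ for every algebraic set $W$ of dimension less than $m$,
  \cite[Thm.~8.2.4]{Del74}.  Applied to the closure of $\psi(N)$, this gives
  Item~\ref{il:h1}.

  For Item~\ref{il:h2}, let $Z \subsetneq N$ be a Zariski closed set outside of
  which the resolution is isomorphic, and let $Z' \subset N'$ be its preimage.
  Both have dimension less than $m$.  The exact sequence of mixed Hodge
  structures
  \[
    H^{m-1}(Z') \to H^m(N) \to H^m(N') \oplus H^m(Z) \to H^m(Z')
  \]
  thus shows that $F^m H^m(N) \to F^m H^m(N')$ is bijective.  The map $F^m
  H^m(Y) \to F^m H^m(N)$ is bijective by assumption.
\end{proof}

\begin{notation}[Fibre powers and modular forms]\label{not:kuga}
  Let $\sA \to R$ be a principally polarized Abelian scheme over a smooth
  quasi-projective variety, and let $\sL$ be the determinant of its Hodge
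  bundle.  Write $\sA^j$ for the $j$-fold fibre product over $R$.  Regular forms
  of top degree on $\sA^j$ are the same as sections of $\omega_R \otimes
  \sL^{\otimes j}$.

  A smooth projective compactification $\overline{R}$ of $R$ is \emph{adapted}
  if its boundary $B$ is a simple normal crossing divisor and if the moduli map
  extends to a morphism $\overline{R} \to \cA_h^*$.  Adapted compactifications
  exist by resolution of singularities.  Modular forms of weight one define an
  ample $\bQ$-line bundle on $\cA_h^*$, whose pull-back to $\overline{R}$ is
  denoted by $\lambda$.  We only consider those $j$ that are multiples of a
  fixed positive integer, chosen so that $j \lambda$ is a line bundle extending
  $\sL^{\otimes j}$.
\end{notation}

\begin{lem}\label{lem:modular}
  In the setting of Notation~\ref{not:kuga}, we have an inclusion
  \[
    H^0\bigl(\overline{R},\, K_{\overline{R}} + B + j \lambda\bigr) \subseteq \Olog(\sA^j).
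  \]
\end{lem}
\begin{proof}
  Let $\omega$ be the form on $\sA^j$ given by a section on the left.  Work near
  a point of $\overline{R}$, where $B$ has the reduced equation $t$ and
  $j\lambda$ has a generator $e$.  Integration along the fibres defines a norm
  on $\sL^{\otimes j}$.  This is the pull-back of the Petersson norm, which has
  logarithmic singularities along the boundary of $\cA_h^*$,
  \cite[Sect.~V.4]{FC90}.  In particular, $\|e\|^2 = O(|t|^{-\varepsilon})$ for
  every $\varepsilon > 0$.  By Fubini's theorem, $|t|^{2\varepsilon} \cdot
  \omega \wedge \overline{\omega}$ is therefore integrable over the preimage of
  a small neighbourhood, for every $\varepsilon > 0$.

  Choose a simple normal crossing compactification of $\sA^j$ that maps to
  $\overline{R}$.  If $\omega$ has a pole of order $a$ along a boundary
  component and $t$ vanishes there to order $b$, integrability gives
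  $\varepsilon b - a > -1$ for every $\varepsilon > 0$.  Hence $a \leq 1$.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:whitehead}}

\subsubsection*{Step 1: Setup and dominance}

Since $\varphi$ is isomorphic on fundamental groups, the normal scheme $M
\times_X X'$ is connected, hence a variety.  Its projection to $X'$ is a
homotopy equivalence.  Both assertions can be checked after \'etale base change,
so we may assume that $\sA$ is defined over $X$.

The map $\sA^j \to X$ is a topological fibre bundle.  For every $j$, the base
change
\[
  \psi_j : M \times_X \sA^j \to \sA^j
\]
of $\varphi$ is therefore a homotopy equivalence, and Lemma~\ref{lem:hodge}
applies to it.  Choose an adapted compactification $\overline{X}$.  The moduli
map is generically finite, so $\lambda$ is big and $K_{\overline{X}} + j\lambda$
has non-zero sections for $j \gg 0$.  By Lemma~\ref{lem:modular} and
Item~\ref{il:h1}, the morphism $\psi_j$ is dominant.  Then, so is $\varphi$.

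Assume from now on that $\dim M = \dim X$.  Choose a projective resolution $R
\to M$, pull $\sA$ back to $R$, and choose an adapted compactification
$\overline{R}$ with boundary $B$ that admits a morphism to $\overline{X}$.  The
class $\lambda$ is nef and big on $\overline{R}$.  Since $R \times_X \sA^j$ is a
resolution of $M \times_X \sA^j$, Lemma~\ref{lem:modular} and Item~\ref{il:h2}
combine to give the following.

\begin{claim}\label{claim:descend}
  Every section of $K_{\overline{R}} + B + j\lambda$ is, over $R$, the pull-back
  of a regular section of $\omega_X \otimes \sL^{\otimes j}$ on $X$.  \qed
\end{claim}

\subsubsection*{Step 2: The morphism $\varphi$ is birational}

For $j \gg 0$, the linear system $|K_{\overline{R}} + j\lambda|$ defines a
birational map.  Quotients of its sections thus generate the function field
$\bC(M)$.  By Claim~\ref{claim:descend}, these quotients lie in $\bC(X)$.

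\subsubsection*{Step 3: The inverse is defined in codimension one}

Let $D \subset X$ be a prime divisor and let $\overline{D} \subset \overline{R}$
be the strict transform of its closure.  The birational morphism $\overline{R}
\to \overline{X}$ is isomorphic over the generic point of $D$.  To show that
$\varphi^{-1}$ is defined at this point, it suffices to show that $\overline{D}$
meets $R$.

If it does not, then $\overline{D}$ is a component of $B$, and is hence smooth.
The restriction $\lambda|_{\overline{D}}$ is big, because the moduli map is
quasi-finite on $D$.  For $j \gg 0$, there is thus a non-zero section of
$K_{\overline{D}} + j\lambda|_{\overline{D}}$.  The Kawamata-Viehweg vanishing
theorem gives $H^1(\overline{R},\, K_{\overline{R}} + j\lambda) = 0$, so this
section is the residue of a section of $K_{\overline{R}} + \overline{D} +
j\lambda$.  Seen as a rational section of $\omega_X \otimes \sL^{\otimes j}$,
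the latter has a pole along $D$.  This contradicts Claim~\ref{claim:descend}.

\subsubsection*{Step 4: The morphism $\varphi$ is an open immersion}

Let $U \subseteq X$ be the domain of $\varphi^{-1}$.  By Step~3, its complement
has codimension at least two.  As a section of the separated morphism
$\varphi^{-1}(U) \to U$, the map $\varphi^{-1}$ is a closed immersion.  Its
image is dense, so we may identify $U$ with its full preimage in $M$.  The five
lemma and smoothness of $X$ then give
\[
  H^2(M,\, U;\, \bZ) \cong H^2(X,\, U;\, \bZ) = 0.
\]
Let $\sH$ be a very ample line bundle on $M$, and extend $\sH|_U$ to a line
bundle $\sG$ on $X$.  The bundle $\sH \otimes \varphi^* \sG^{-1}$ comes with a
trivialization over $U$.  This is a rational section whose divisor $E$ is
supported on $M \setminus U$, and it defines a relative Chern class in $H^2(M,\,
U;\, \bZ)$.  Take a general point of a component of $E$, where $M$ is smooth by
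normality.  The value of the relative class on a small transversal disc is the
multiplicity of that component.  It follows that $E = 0$.  Using normality
again, the identification of $\sH$ with $\varphi^* \sG$ extends from $U$ to $M$.

Now, given any section of $\sH$, its restriction to $U$ extends to a section of
$\sG$ on $X$.  Every section of $\sH$ is therefore pulled back from $X$, and the
embedding of $M$ given by sections of $\sH$ is constant on the fibres of
$\varphi$.  In other words, $\varphi$ is injective.  By Zariski's Main Theorem,
it is an open immersion.

\subsubsection*{Step 5: End of proof}

By assumption, $H^\bullet(X,\, M;\, \bZ) = 0$.  Poincar\'e duality identifies
these groups with the Borel-Moore homology of the algebraic set $X \setminus M$.
A non-empty algebraic set has a non-zero fundamental class, so $M = X$.  \qed

\section{Strong rigidity for smooth covers of the moduli space}
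\label{sec:3}

\begin{thm}[Strong rigidity of moduli spaces]\label{thm:rigid}
  Assume that $3g-3+n \geq 3$, and let $\Gamma \subset \Mod_{g,n}$ be
  torsion-free and of finite index.  Let $M$ be a normal quasi-projective
  variety and let $f : M \to X_\Gamma$ be a homotopy equivalence.  After
  replacing $M$ by its conjugate if necessary, the following holds.
  \begin{enumerate}
    \item The map $f$ is homotopic to a unique morphism $\varphi : M \to
    X_\Gamma$.

    \item The morphism $\varphi$ is dominant.  In particular, $\dim M \geq
    3g-3+n$.

    \item If $\dim M = 3g-3+n$, then $\varphi$ is an isomorphism.
  \end{enumerate}
\end{thm}

\begin{rem}[The assumptions on $M$ are necessary]
  The product $X_\Gamma \times \bC$ is homotopy equivalent to $X_\Gamma$.
  Pinching $X_\Gamma$ along a tangent vector gives a non-normal variety that is
  homeomorphic to $X_\Gamma$.  Finally, $X_\Gamma$ is the interior of a compact
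  manifold with boundary.  Removing a collar, one obtains a K\"ahler manifold
  that is diffeomorphic to $X_\Gamma$.  By Lemma~\ref{lem:algebraic} below, it
  is not biholomorphic to any quasi-projective variety.
\end{rem}

\subsection{Preparation for the proof of Theorem~\ref*{thm:rigid}}

We use two theorems from Teichm\"uller theory.  A subgroup of $\Mod_h$ is called
\emph{sufficiently large} if it contains two pseudo-Anosov elements with
disjoint sets of fixed points in the Thurston boundary.

\begin{thm}[Pluriharmonic maps, Daskalopoulos-Mese \cite{DMa,DMb}]\label{thm:harmonic}
  Let $R$ be a smooth quasi-projective variety with universal cover
  $\wtilde{R}$, let $h \geq 2$, and let $\rho : \pi_1(R) \to \Mod_h$ be a
  homomorphism with sufficiently large image.  Then, there is a
  $\rho$-equivariant map $u : \wtilde{R} \to \cT_h$ that is pluriharmonic for
  the Weil-Petersson metric.  If $u$ has real rank at least three at one point,
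  then $u$ is holomorphic or conjugate-holomorphic.  \qed
\end{thm}

The case of finite energy is \cite[Thm.~1.1]{DMa}, and the assumption on the
energy is removed in \cite{DMb}.  The map constructed there takes values in a
single stratum of the Weil-Petersson completion.  This stratum is $\cT_h$,
because pseudo-Anosov elements preserve no other.

\begin{thm}[Rigidity of families, Imayoshi-Shiga \cite{IS88}]\label{thm:IS}
  Let $C$ be a smooth quasi-projective curve and assume that $2g-2+n > 0$.  If
  two non-constant holomorphic maps $\wtilde{C} \to \cT_{g,n}$ are equivariant
  for the same homomorphism $\pi_1(C) \to \Mod_{g,n}$, then they are equal.
  \qed
\end{thm}

\begin{rem}[Higher-dimensional bases]\label{rem:IS}
  Theorem~\ref{thm:IS} remains true if $C$ is replaced by any normal
  quasi-projective variety.  Indeed, through a general point there is an
  algebraic curve in whose tangent direction both maps have non-zero derivative,
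  and we may apply the theorem to its normalization.
\end{rem}

The following standard construction removes the marked points.  We write
$\Mod_h[3]$ for the group of mapping classes that act trivially on homology
modulo three.  It is torsion-free, \cite[Sect.~6.4]{FM12}.

\begin{lem}\label{lem:cover}
  In the setting of Theorem~\ref{thm:rigid}, there exist a number $h \geq 2$, a
  finite subgroup $G \subset \Mod_h$, a normal subgroup $\Gamma' \subseteq
  \Gamma$ of finite index, and an embedding $\Gamma' \hookrightarrow \Mod_h[3]$
  with the following properties.
  \begin{enumerate}
    \item The group $\Gamma'$ is sufficiently large and commutes with $G$.

    \item There is a $\Gamma'$-equivariant biholomorphism between $\cT_{g,n}$
    and the submanifold of $G$-fixed points in $\cT_h$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $S$ be a closed surface of genus $g$ with a set $P$ of $n$ marked points.
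  As $\pi_1(S \setminus P)$ is residually finite, it has a characteristic
  subgroup of finite index that contains none of the simple loops around the
  points of $P$.  We obtain a Galois cover $S' \to S$ with group $G$ that is
  ramified at every point over $P$, and nowhere else.  Since $3g-3+n \geq 3$,
  the Hurwitz formula shows that $S'$ has genus $h \geq 2$.  Pulling back
  complex structures identifies $\cT_{g,n}$ with the fixed locus of $G$ in
  $\cT_h$, \cite{Hrv71}.

  Every homeomorphism of $(S,P)$ lifts to $S'$.  The lifts form an extension $1
  \to G \to N \to \Mod_{g,n} \to 1$, with a homomorphism $N \to \Mod_h$ that is
  injective on $G$.  The preimage of $\Mod_h[3]$ is a normal subgroup of finite
  index in $N$ that meets $G$ trivially.  It therefore commutes with $G$ and
  maps isomorphically onto a normal subgroup of $\Mod_{g,n}$.  Let $\Gamma'$ be
  the intersection of this subgroup with $\Gamma$.  The map $\Gamma' \to
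  \Mod_h[3]$ is injective, because $\Gamma'$ acts freely on $\cT_{g,n}$.

  As a subgroup of finite index in $\Mod_{g,n}$, the group $\Gamma'$ contains
  two pseudo-Anosov elements without common invariant foliation.  Since all
  points over $P$ are ramified, the lifted foliations have no one-pronged
  singularities.  The lifted elements are thus pseudo-Anosov, and again have no
  invariant foliation in common.
\end{proof}

\begin{lem}\label{lem:algebraic}
  The variety $X_\Gamma$ is of Torelli type.  Every holomorphic map from a
  normal quasi-projective variety $M$ to $X_\Gamma$ is algebraic.
\end{lem}
\begin{proof}
  Passing to finite \'etale covers, we may assume that $\Gamma = \Gamma'$.  The
  covering curves of Lemma~\ref{lem:cover} form a family over $X_\Gamma$, which
  is algebraic by Riemann's existence theorem.  Its moduli map $X_\Gamma \to
  \Mod_h[3] \backslash \cT_h$ is immersive, hence quasi-finite.  By Torelli's
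  theorem, the relative Jacobian defines a quasi-finite morphism from $X_\Gamma$
  to the level-three cover $\cA_h[3]$ of $\cA_h$.  This is the first assertion.

  Given a holomorphic map $M \to X_\Gamma$, its composition with $X_\Gamma \to
  \cA_h[3]$ is algebraic by Borel's theorem, \cite{Bor72}.  The algebraic set $M
  \times_{\cA_h[3]} X_\Gamma$ has dimension at most $\dim M$, and contains the
  graph of the given map as a closed, irreducible analytic subset of dimension
  $\dim M$.  The graph is then an irreducible component, hence algebraic.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:rigid}}

\subsubsection*{Step 1: Setup}

Use $f$ to identify $\pi_1(M)$ with $\Gamma$.  The universal cover $\wtilde{M}$
is contractible.  With the notation of Lemma~\ref{lem:cover}, set $M' := \Gamma'
\backslash \wtilde{M}$ and choose a projective resolution $R \to M'$.  As $M'$
is normal, the resolution has connected fibres and $\pi_1(R) \to \Gamma'$ is
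surjective.  Theorem~\ref{thm:harmonic} therefore gives a $\Gamma'$-equivariant
pluriharmonic map
\[
  u : R \times_{M'} \wtilde{M} \to \cT_h.
\]

\subsubsection*{Step 2: Descent to $\wtilde{M}$}

The squared Weil-Petersson distance to a point is a convex function.  Its
pull-back under $u$ is thus subharmonic on every holomorphic curve, and $u$ is
constant on compact curves.  The fibres of the proper map $R \times_{M'}
\wtilde{M} \to \wtilde{M}$ are connected and projective.  It follows that $u$
descends to a continuous, $\Gamma'$-equivariant map $v : \wtilde{M} \to \cT_h$.

\subsubsection*{Step 3: Holomorphicity}

\begin{claim}\label{claim:rank}
  The map $u$ has real rank at least three at some point.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:rank}]
  A pants decomposition has $3g-3+n \geq 3$ curves.  Suitable powers of the Dehn
  twists about three of them generate a subgroup $A \cong \bZ^3$ of $\Gamma'$.
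  The group $A$ acts freely and properly discontinuously on the contractible
  spaces $\wtilde{M}$ and $\cT_h$.  We obtain homotopy equivalences
  \[
    A \backslash \wtilde{M} \xrightarrow{\;v\;} A \backslash \cT_h \xrightarrow{\;\beta\;} (S^1)^3,
  \]
  where $\beta$ can be chosen to be smooth.  The composition is non-zero on
  third homology, and is hence surjective.  Since $u$ and $v$ have the same
  image, the smooth map $R \times_{M'} \wtilde{M} \to (S^1)^3$ induced by $u$
  and $\beta$ is surjective as well.  By Sard's theorem, it has rank three
  somewhere.
\end{proof}

By Theorem~\ref{thm:harmonic}, we may replace $M$ by its conjugate if necessary
and assume that $u$ is holomorphic.  Since $\wtilde{M}$ is normal, $v$ is then
holomorphic, too.

\subsubsection*{Step 4: End of proof}

If $a \in G$, then $a \circ v$ is non-constant, holomorphic and
$\Gamma'$-equivariant.  Remark~\ref{rem:IS} shows that $a \circ v = v$, so that
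$v$ takes values in $\cT_{g,n}$.  If $\gamma \in \Gamma$, then $\gamma^{-1}
\circ v \circ \gamma : \wtilde{M} \to \cT_{g,n}$ is likewise
$\Gamma'$-equivariant, because $\Gamma'$ is normal in $\Gamma$.  It equals $v$
for the same reason.  Consequently, $v$ descends to a holomorphic map $\varphi :
M \to X_\Gamma$, which is algebraic by Lemma~\ref{lem:algebraic}.

The maps $\varphi$ and $f$ agree on fundamental groups.  As $X_\Gamma$ is
aspherical, they are homotopic.  Any other morphism homotopic to $f$ has a
$\Gamma$-equivariant lift, and equals $\varphi$ by Remark~\ref{rem:IS}.  The
remaining assertions follow from Theorem~\ref{thm:whitehead}, which applies by
Lemma~\ref{lem:algebraic}.  \qed

\section{Topological characterization of the singular moduli spaces}
\label{sec:4}

We assume throughout this section that $g \geq 4$.  All moduli spaces below are
defined over the real numbers, so that they are isomorphic to their conjugates.

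\begin{thm}[Topological $\cM_{g,n}$]\label{thm:coarse}
  Let $M$ be a normal quasi-projective variety that is homeomorphic to
  $\cM_{g,n}$.  Then, $M \cong \cM_{g,n}$.
\end{thm}

\begin{defn}[Satake compactification]
  The \emph{normalized Satake compactification} $\cS_g$ is the normalization of
  the closure of the Jacobian locus in $\cA_g^*$.
\end{defn}

\begin{thm}[Satake compactification]\label{thm:satake}
  Let $M$ be a normal projective variety that is homeomorphic to $\cS_g$.  Then,
  $M \cong \cS_g$.
\end{thm}

\begin{thm}[Deligne-Mumford compactification]\label{thm:dm}
  Let $M$ be a normal projective variety and let $f : M \to \Mbar_{g,n}$ be a
  homeomorphism.  If $B := f^{-1}(\partial \Mbar_{g,n})$ is Zariski closed, then
  $(M,B) \cong (\Mbar_{g,n}, \partial \Mbar_{g,n})$.
\end{thm}

\subsection{Topological singularities}

The following observation is the algebraic form of the lemma in
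\cite[Sect.~2.1]{GKP}.

\begin{lem}\label{lem:strata}
  Let $M$ be a variety and let $Z \subseteq M$ be the set of points at which the
  germ of $M$ has some given topological property.  Then, the Euclidean closure
  of $Z$ is Zariski closed.
\end{lem}
\begin{proof}
  Choose an algebraic Whitney stratification with connected strata.  The
  homeomorphism type of the germ is constant along each stratum,
  \cite[Part~I, Sect.~1.4]{GM88}.  The set $Z$ is thus a union of strata, and
  hence constructible.
\end{proof}

Quotient singularities can be topologically invisible.  If $I^*$ is the binary
icosahedral group, then $\bC \times (\bC^2/I^*)$ is a topological manifold, by
the double suspension theorem of Edwards and Cannon \cite{Can79}.  We need to
check that nothing of the kind occurs in $\cM_{g,n}$.

\begin{lem}\label{lem:topsing}
  Let $\Sigma \subset \cM_{g,n}$ be the locus of pointed curves with non-trivial
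  automorphisms.  Then, $\cM_{g,n} \setminus \Sigma$ is exactly the set of
  points where $\cM_{g,n}$ is a topological manifold.
\end{lem}
\begin{proof}
  The complement of $\Sigma$ is smooth, and the manifold locus is open.  It
  therefore suffices to consider a general point of a component of $\Sigma$,
  say of codimension $c$.  There, $\cM_{g,n}$ is locally the product of a smooth
  germ and $\bC^c/H$, where $H \neq \{1\}$ is the automorphism group.  Because
  the point is general in a component, $H$ acts freely on the sphere $S^{2c-1}$.

  By the Hurwitz formula, the curves with automorphisms form a subset of $\cM_g$
  whose components have dimension at most $2g-1$, with equality only for the
  hyperelliptic locus; see \cite{Rau62}.  In particular, $c \geq 2$.  The group
  $H$ is cyclic if $n > 0$.  It is also cyclic if $n=0$ and $c=2$, for then
  $g=4$ and the curve is a general hyperelliptic one.

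  If $\cM_{g,n}$ were a manifold at our point, then local homology would show
  that $S^{2c-1}/H$ is an integral homology sphere.  The group $H$ would be
  perfect, and in particular $c \geq 3$.  By a theorem of Zassenhaus,
  \cite[Sect.~6.2]{Wol11}, the only non-trivial perfect group that acts freely
  and linearly on a sphere is $I^*$.  But then
  \[
    H_3\bigl(S^{2c-1}/H,\, \bZ\bigr) = H_3\bigl(I^*,\, \bZ\bigr) = \bZ/120,
  \]
  which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref*{thm:coarse}}
\label{sec:coarse}

\subsubsection*{Step 1: A cover of $M$}

Let $f : M \to \cM_{g,n}$ be a homeomorphism.  Choose a torsion-free normal
subgroup $\Gamma \subset \Mod_{g,n}$ of finite index, with quotient $Q$.  The
morphism $X_\Gamma \to \cM_{g,n}$ is Galois with group $Q$, and \'etale over the
complement of $\Sigma$.  By Lemmas~\ref{lem:strata} and \ref{lem:topsing}, the
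set $M_0 := M \setminus f^{-1}(\Sigma)$ is Zariski open.  Pull the cover back to
$M_0$, where it is algebraic by Riemann's existence theorem.  Let $\tau :
\what{M} \to M$ be the normalization of $M$ in this cover.  The variety
$\what{M}$ is normal and quasi-projective, and $M = \what{M}/Q$.

The topological space $\what{M}$ is determined by the topological cover of $M_0$
and by the inclusion $M_0 \subseteq M$.  Indeed, a proper algebraic subset of a
normal variety does not disconnect any connected open set.  A point of
$\what{M}$ over $x \in M$ is therefore the same as a compatible choice of a
connected component of $\tau^{-1}(U \cap M_0)$ for every open neighbourhood $U$
of $x$, and these components define a basis of the topology; compare
\cite{Fox57}.  The same description applies to $X_\Gamma \to \cM_{g,n}$.  Hence,
$f$ lifts to a $Q$-equivariant homeomorphism $\what{f} : \what{M} \to X_\Gamma$.

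\subsubsection*{Step 2: End of proof}

Homeomorphic varieties have the same dimension.  After conjugating $M$ if
necessary, Theorem~\ref{thm:rigid} gives an isomorphism $\varphi : \what{M} \to
X_\Gamma$ that is homotopic to $\what{f}$.  For every $q \in Q$, the morphism
$q^{-1} \circ \varphi \circ q$ is homotopic to $q^{-1} \circ \what{f} \circ q =
\what{f}$.  By uniqueness, it equals $\varphi$.  The isomorphism $\varphi$ is
thus $Q$-equivariant, and descends to an isomorphism $M \to \cM_{g,n}$.  \qed

\subsection{Proof of Theorem~\ref*{thm:satake}}

\subsubsection*{Step 1: Setup}

The Torelli map extends to a birational morphism $\pi : \Mbar_g \to \cS_g$,
which records the polarized Jacobian of the normalization of a stable curve,
\cite{Nam73}.  It identifies $\cM_g$ with an open subset of $\cS_g$ whose
complement is the image of the boundary divisors $\Delta_0, \ldots,
\Delta_{\lfloor g/2 \rfloor}$.  Letting an elliptic tail degenerate, one sees
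that $\pi(\Delta_0) \subset \pi(\Delta_1)$.

For $i \geq 1$, a general point $y \in \pi(\Delta_i)$ corresponds to the product
of the Jacobians of general curves $C_1$ and $C_2$ of genus $i$ and $g-i$.  It
lies in the image of no other boundary divisor.  The fibre $F := \pi^{-1}(y)$
parametrizes the ways to glue $C_1$ and $C_2$, so that topologically
\[
  F = C_2 \quad \text{if } i = 1, \qquad
  F = (C_1/\Aut C_1) \times (C_2/\Aut C_2) \quad \text{if } i \geq 2.
\]
The codimension of $\pi(\Delta_i)$ in $\cS_g$ is $c := \dim F + 1$, which is two
or three.

\subsubsection*{Step 2: The boundary is topologically visible}

\begin{claim}\label{claim:visible}
  The boundary $\cS_g \setminus \cM_g$ is the closure of the set of points where
  $\cS_g$ does not have the local rational homology of a manifold.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:visible}]
  Quotient singularities are rational homology manifolds, so we only need to
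  consider the points $y$ of Step~1.  Near $y$, the space $\cS_g$ is the
  topological product of a ball and a $c$-dimensional transversal slice $V$,
  which is the cone over its link $L$.  Since $y$ is general, we may cut out $V$
  by general hyperplanes.  Its preimage $\pi^{-1}(V)$ then has quotient
  singularities, retracts to $F$, and agrees with $V$ outside of $F$.  Lefschetz
  duality gives exact sequences
  \[
    H_{2c-k}(F,\, \bQ) \to H^k(F,\, \bQ) \to H^k(L,\, \bQ).
  \]
  If $i=1$, take $k=1$.  The group on the left vanishes and the one in the
  middle does not.  If $i \geq 2$, take $k=2$.  The group on the left has rank
  one and the one in the middle has rank at least two.  In either case, $L$ is
  not a rational homology sphere of dimension $2c-1$.
\end{proof}

\subsubsection*{Step 3: End of proof}

Let $B \subset M$ be the preimage of the boundary under a homeomorphism.  By
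Claim~\ref{claim:visible} and Lemma~\ref{lem:strata}, the set $B$ is Zariski
closed.  It has codimension two, and Theorem~\ref{thm:coarse} identifies $M
\setminus B$ with $\cM_g$.

The divisor class group of $\cM_g$ has rank one, \cite{Har83,AC87}.  If $H$ and
$H'$ are ample divisors on $M$ and on $\cS_g$, there are thus integers $a > 0$
and $b$ such that $aH \sim bH'$ on $\cM_g$.  Both varieties are normal and both
boundaries have codimension at least two.  We obtain an isomorphism of graded
rings,
\[
  \bigoplus_{k \geq 0} H^0\bigl(M,\, kaH\bigr) \cong \bigoplus_{k \geq 0} H^0\bigl(\cS_g,\, kbH'\bigr).
\]
The graded pieces on the left have unbounded dimension, so $b > 0$.  Taking
$\operatorname{Proj}$ gives $M \cong \cS_g$.  \qed

\begin{rem}[Compactifications with small boundary]\label{rem:small}
  The last argument shows that $\cS_g$ is the only normal projective
  compactification of $\cM_g$ whose boundary contains no divisor.  Its boundary
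  has codimension exactly two.
\end{rem}

\subsection{Proof of Theorem~\ref*{thm:dm}}

\subsubsection*{Step 1: Local monodromy}

Apply the proof of Theorem~\ref{thm:coarse} to the restriction of $f$ to $M
\setminus B$.  After conjugating $M$ if necessary, it identifies $M \setminus B$
with $\cM_{g,n}$, and the cover $\tau$ constructed from $f$ with $X_\Gamma \to
\cM_{g,n}$.  In particular, the domain of $\tau$ carries the universal family.

\begin{claim}\label{claim:local}
  Every point $x \in M$ has a neighbourhood $U$ such that all connected
  components of $\tau^{-1}(U \setminus B)$ have virtually Abelian fundamental
  group.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:local}]
  The assertion is topological, so we may use $f$ and $\what{f}$ to check it for
  $\Mbar_{g,n}$.  The stack of stable curves is locally the quotient of a
  polydisc by a finite group, with boundary given by coordinate hyperplanes,
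  \cite[Chapt.~XI and XII]{ACG11}.  The fundamental groups in question are thus
  commensurable with that of a product of discs and punctured discs.
\end{proof}

\subsubsection*{Step 2: Extension of the isomorphism}

\begin{claim}\label{claim:extend}
  The isomorphism $M \setminus B \to \cM_{g,n}$ extends to a morphism $\mu : M
  \to \Mbar_{g,n}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{claim:extend}]
  Let $W \subset M \times \Mbar_{g,n}$ be the closure of the graph.  By
  Zariski's Main Theorem, it suffices to show that $W \to M$ is finite.  Assume
  to the contrary that the fibre over a point $x \in B$ contains a curve.
  Choose an irreducible surface in $W$ that contains this curve and does not map
  into $B$.  By stable reduction, the surface is the image of a smooth
  projective surface $Y$ with the following properties.  The induced map $p : Y
  \to M$ factors via $\tau$ over $M \setminus B$, and the pull-back of the
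  universal family extends to a family of stable curves over $Y$.  By
  construction, $p^{-1}(x)$ contains an irreducible curve $C$ whose moduli map
  to $\Mbar_{g,n}$ is not constant.

  Remove finitely many points to obtain a smooth curve $C^\circ \subset C$ that
  meets no other component of $p^{-1}(B)$, and over which the stable curves have
  constant topological type.  Let $K \subset C^\circ$ be a compact deformation
  retract, and let $T \to K$ be the circle bundle of a thin tubular
  neighbourhood.  With $U$ as in Claim~\ref{claim:local}, we may assume that
  $p(T) \subset U \setminus B$.  The family of smooth curves over $T$ therefore
  has virtually Abelian monodromy.  This monodromy preserves the set of
  vanishing cycles, and collapsing them yields the monodromy of the stable
  family over $C^\circ$.  As $\pi_1(T) \to \pi_1(C^\circ)$ is surjective, the
  latter is virtually Abelian as well.

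  Replace $C^\circ$ by a finite \'etale cover and normalize the stable family.
  We obtain finitely many families of smooth hyperbolic pointed curves, each
  with Abelian monodromy $\rho$.  Let $w : \wtilde{C^\circ} \to \cT_{g',n'}$ be
  the classifying map of one of them, and assume that $w$ is not constant.  For
  every $\gamma \in \pi_1(C^\circ)$, the map $\rho(\gamma) \circ w$ is again
  $\rho$-equivariant, and hence equals $w$ by Theorem~\ref{thm:IS}.  So $w$
  descends to $C^\circ$.  But Teichm\"uller space is a bounded domain, and
  bounded holomorphic functions on $C^\circ$ are constant.

  All classifying maps are therefore constant.  The same is then true for the
  moduli map of $C$, which is a contradiction.
\end{proof}

\subsubsection*{Step 3: End of proof}

Write $d := 3g-3+n$.  The number of prime divisors contained in $B$ is the rank
of $H_{2d-2}(B,\, \bZ)$.  It thus equals the number of components of $\partial
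\Mbar_{g,n}$.  The strict transforms of these components are distinct divisors
in $B$, so they account for all of them, and $\mu$ contracts no divisor.  On the
other hand, $\Mbar_{g,n}$ is $\bQ$-factorial, so the exceptional set of the
projective birational morphism $\mu$ is empty or of pure codimension one.  It
follows that $\mu$ is an isomorphism.  \qed

\begin{question}
  Is every normal projective variety that is homeomorphic to $\Mbar_g$
  isomorphic to $\Mbar_g$?
\end{question}

\end{document}
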